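\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{org}{Organization}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bd}{\mathbf{d}}
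\newcommand{\be}{\mathbf{e}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\HFL}{\widehat{HFL}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\rank}{rank}

\title{Floer homology of twist families over integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cohomology of the powers of any line bundle on any projective scheme over $\Z$ is the link Floer homology, in one Alexander grading, of a twist family of links in $S^3$, up to a fixed multiplicity and torsion of bounded exponent. The same groups are direct summands of the monopole Floer homology of homology spheres obtained by surgery on a fixed link. Our proof is based on explicit Heegaard diagrams whose Floer complexes are the chain complexes of periodic cubical complexes. As applications, we obtain a twist family whose rank in one grading has a transcendental growth constant, one whose torsion contains an elliptic divisibility sequence, and one in which every finite abelian group appears. We also realize every finitely generated module over $\Z[u_1^{\pm1},\dots,u_k^{\pm1}]$ in sutured Floer homology with local coefficients.
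\end{abstract}

\maketitle

\section{Introduction}

Floer homology is usually computed for a whole family of Dehn surgeries at once, by means of the surgery exact triangle. Qiu--Ye \cite{QY} recently established this triangle over $\Z$ in monopole theory, using a local system over $\Z[u^{\pm1}]$. For the Heegaard Floer counterpart, see Abouzaid--Manolescu \cite{AM}. This raises the question of which groups, and which modules over Laurent polynomial rings, the integral theory can produce in such a family.

For a single manifold, the first issue is torsion. Jabuka--Mark \cite{JM} found torsion for products of a surface and a circle. Very recently, Cheng--Li--Wang \cite{CLW} constructed, for each $m\ge2$, a knot in $S^3$ and a homology sphere whose Floer homology has a summand $\Z/m$. They did so by splitting certain simplicial chain complexes off grid complexes.

For families, the known results say that the behavior is simple. Under twisting along one unknot, knot Floer homology over $\Z/2$ stabilizes and its dimension is eventually linear in the number of twists; see Lambert-Cole \cite{LC} and Azarpendar \cite{Aza}. Likewise, the Dehn fillings of one torus boundary are governed by a finite collection of curves \cite{HRW}.

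In this paper, we show that with several twisting circles the behavior is as complicated as projective algebraic geometry. The motivation is the observation that the triangle for the slopes $-1/n$, $-1/(n+1)$, and $0$ has the shape of the sequence $\cO(n)\to\cO(n+1)\to\cO_{\mathrm{pt}}$ on a curve; compare Lekili--Perutz \cite{LP}. Coefficients are in $\Z$ unless stated otherwise, and $HM$ denotes the ``to'' version of monopole Floer homology.

\begin{definition}
Let $L\subset S^3$ be a link, and let $c_1\cup\dots\cup c_k$ be an unlink in its complement such that each $c_i$ has linking number zero with each component of $L$. For $\bn\in\Z^k$, let $L_\bn\subset S^3$ be the image of $L$ after $(-1/n_i)$-surgery on each $c_i$. We call $(L_\bn)$ a \emph{twist family}. For a fixed $\mathbf a\in\{\pm1\}^k$, the links $L_n=L_{n\mathbf a}$ with $n\in\Z$ form a \emph{one-parameter twist family}.
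\end{definition}

The genus and the simplicial volume are bounded in a twist family. If $(K_\bn)$ is a twist family of knots, then the homology spheres $S^3_1(K_\bn)$ are surgeries on one fixed link. Our main theorem is the following.

\begin{theorem}\label{thm: main}
Let $V$ be a projective scheme over $\Z$, let $\cL$ be a line bundle on $V$, and let $\cG$ be a coherent sheaf on $V$. There exist positive integers $d,D$ and a one-parameter twist family of two-component links $L_n\subset S^3$ such that, for every $n\in\Z$, there is an Alexander bigrading $h_n$ with
\[
\HFL(L_n,h_n)\cong H^*(V,\cG\otimes\cL^{n})^{\oplus d}\oplus T_n,\qquad D\cdot T_n=0.
\]
Moreover, there is a one-parameter twist family of knots $K_n\subset S^3$ such that this group is a direct summand of $\HFK(K_n)$ and of $HF^+(S^3_1(K_n))\cong HM(S^3_1(K_n))$.
\end{theorem}

We deduce it from a statement with independent parameters. Write $\bP=(\bP^1_\Z)^k$.

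\begin{theorem}\label{thm: sheaf}
Let $\cF$ be a bounded complex of coherent sheaves on $\bP$. There exist a positive integer $D$ and a twist family of two-component links $L_\bn$ such that, for every $\bn\in\Z^k$, there is an Alexander bigrading $h_\bn$ with
\[
\HFL(L_\bn,h_\bn)\cong\bH^*(\bP,\cF(\bn))\oplus T_\bn,\qquad D\cdot T_\bn=0.
\]
If $\cF$ is the cone of a map between direct sums of line bundles, for example the structure sheaf of a hypersurface, then we can take $T_\bn=0$. Moreover, there is a twist family of knots $K_\bn$ such that this group is a direct summand of $\HFK(K_\bn)$ and of $HF^+(S^3_1(K_\bn))\cong HM(S^3_1(K_\bn))$.
\end{theorem}

The $0$-surgeries on the twisting circles give a result on local coefficients.

\begin{theorem}\label{thm: local}
Let $R=\Z[u_1^{\pm1},\dots,u_k^{\pm1}]$ and let $\phi:R^a\to R^b$ be any matrix. There exist a balanced sutured manifold $M$ with $\Z[H_2(M)]=R$, a spin$^c$ structure $\fs$, and an orientation system, such that the fully twisted sutured Floer complex of $(M,\fs)$ is homotopy equivalent over $R$ to the two-term complex $R^a\xrightarrow{\phi}R^b$.
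\end{theorem}

In particular, every finitely generated $R$-module is a twisted Floer homology group in one degree. Taking $b=1$, we see that every subvariety of an algebraic torus that is defined over $\Z$ is the set of rank one local systems for which such a group is nonzero.

We give three applications. The first shows that, even over $\Q$, the graded ranks in a twist family need not be quasi-polynomial.

\begin{corollary}\label{cor: growth}
There exist a one-parameter twist family of links $L_n$, gradings $h_n$, and a positive integer $d$ with
\[
\rank\HFL(L_n,h_n)=d\Big(\frac32+2\log2\Big)n^4+O(n^3)\qquad(n\to+\infty).
\]
\end{corollary}

For the second, consider the point $P=(0,0)$ on the elliptic curve $y^2+y=x^3-x$, and write $x(nP)=A_n/B_n^2$ in lowest terms. The numbers
\[
B_1,B_2,\ldots=1,1,1,1,2,1,3,5,7,4,23,29,\dots
\]
form an elliptic divisibility sequence, and $\log B_n$ is asymptotic to a positive multiple of $n^2$ \cite[Chapters VIII and IX]{Sil}.

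\begin{corollary}\label{cor: elliptic}
There is a one-parameter twist family of knots $K_n$ such that $\Z/B_n$ is a direct summand of $\HFK(K_n)$ and of $HM(S^3_1(K_n))$ for all $n\ge1$. There is also a one-parameter twist family of links $L_n$, with gradings $h_n$, such that for all but finitely many primes $p$ and all $n\geq 1$,
\[
\HFL(L_n,h_n;\bF_p)\ne0\quad\Longleftrightarrow\quad\text{the order of $P$ modulo $p$ divides $n$.}
\]
\end{corollary}

\begin{corollary}\label{cor: universal}
There is a one-parameter twist family of knots $K_n$ such that $\bigoplus_{j=2}^n(\Z/j)^{n+1}$ is a direct summand of $\HFK(K_n)$ and of $HM(S^3_1(K_n))$ for all $n\ge2$. Hence every finite abelian group is a summand for all sufficiently large $n$, within one family of bounded genus and simplicial volume.
\end{corollary}

\begin{remark}
The closest earlier result is \cite[Theorem 2.1]{CLW}, which already realizes chain complexes of finite simplicial complexes inside Floer complexes. Our construction is different. It realizes periodic complexes, in such a way that Dehn surgery cuts out a box whose size is given by the surgery coefficients. The dictionary between boxes and line bundles is a case of the coherent--constructible correspondence \cite{Bei,FLTZ}, and we prove the part we need. The examples behind Corollaries \ref{cor: growth} and \ref{cor: universal} are modeled on the transcendental volumes of K\"uronya--Lozovanu--Maclean \cite{KLM} and on Singh's torsion in local cohomology \cite{Sin}.
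\end{remark}

\begin{remark}
All computations take place in Heegaard Floer theory. The monopole statements follow from the isomorphism of Kutluhan--Lee--Taubes \cite{KLT}, and the triangle of \cite{QY} is not used in the proofs. We identify one graded piece of the Floer homology and do not compute the others.
\end{remark}

\begin{org}
In \S\ref{sec: diagrams}, we associate Heegaard diagrams to a cubical subcomplex of a torus and compute their Floer complexes in one spin$^c$ structure.

In \S\ref{sec: twist}, we turn these diagrams into twist families in $S^3$.

In \S\ref{sec: sheaves}, we build cubical complexes from coherent sheaves.

In \S\ref{sec: proofs}, we combine these steps to prove the theorems and corollaries.

In \S\ref{sec: further}, we list some questions that remain open.
\end{org}

\section{Heegaard diagrams from cubical complexes}\label{sec: diagrams}

In this section, we carry out the Floer-theoretic computation of the paper. Divide $\R$ into edges of length $1/3$ with vertices $\frac13\Z$, and give $\R^k$ and $\R^k/\Z^k$ the product cell structures. We call their open cells \emph{small cells}. For $n\in\Z\cup\{\infty\}$, put
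\[
J_n=[0,n]\quad(0\le n<\infty),\qquad J_n=(n,0)\quad(n<0),\qquad J_\infty=\R,
\]
and let $J_\bn=\prod_iJ_{n_i}$.

Let $X\subset\R^k/\Z^k$ be a subcomplex, with preimage $\widetilde X\subset\R^k$. Let $C_*(J_\bn,X)$ be freely generated by the small cells in $J_\bn\setminus\widetilde X$, with the cellular differential in which all other cells are discarded. It is a complex of modules over the Laurent polynomial ring generated by the translations in the directions with $n_i=\infty$.

\begin{theorem}\label{thm: cubical}
There are balanced sutured manifolds $M_\bn$ with spin$^c$ structures $\fs_\bn$, for $\bn\in(\Z\cup\{\infty\})^k$, such that $H_2(M_\bn)$ is free on the indices with $n_i=\infty$, and the fully twisted Floer complex of $(M_\bn,\fs_\bn)$ is homotopy equivalent to $C_*(J_\bn,X)$ for a suitable orientation system. For $\bn\in\Z^k$ and any orientation system, we have
\[
SFH(M_\bn,\fs_\bn)\cong H(C_*(J_\bn,X)).
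\]
\end{theorem}

We use the definitions of \cite{Juh06}. A \emph{domain} in a sutured diagram $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta)$ is an integer combination of regions that do not meet $\partial\Sigma$. Put $\delta\cD=\partial(\partial\cD\cap\boldsymbol\alpha)$, and regard generators as $0$-chains. Then $\cD$ goes from $\bx$ to $\by$ if $\delta\cD=\by-\bx$, and such a domain exists exactly when $\bx$ and $\by$ have the same spin$^c$ structure.

A \emph{polygon} is an oriented disk whose sides are labeled alternately by $\alpha$ and $\beta$. Its corners are alternately \emph{initial} and \emph{terminal}, according to whether they have coefficient $-1$ or $+1$ under $\delta$. At an intersection point, opposite quadrants have the same type and adjacent quadrants have different types. The only analytic input is the following fact \cite[Lemma 9.11]{Ras}.
\begin{enumerate}
\item[(P)] An embedded polygon from $\bx$ to $\by$ with convex corners, which contains no other coordinate of $\bx$, has Maslov index one and contributes $\pm1$ to the differential.
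\end{enumerate}

\subsection{Construction of the diagrams}\label{subsec: construction}

We write $e^-$ and $e^+$ for the left and right endpoints of a small edge $e$. Write $X=X_1\cup\dots\cup X_l$ as a union of closures of small cells. A \emph{slab} is a set $\{x:x_i\in\bar e\}$. Two adjacent edges of $\R/\Z$ meet in exactly one vertex, so each $X_v$ is an intersection of slabs:
\[
X_v=\bigcap_{a\in G_v}\{x:x_{i(a)}\in\overline{e(a)}\}.
\]
We take the index sets $G_v$ to be nonempty, disjoint, and cyclically ordered, and we call their elements \emph{gates}. Label the gates by distinct positive multiples $r(a)$ of $3$, and fix $N$ with $N>r(a)+3$ for all $a$ and $N>3$.

\smallskip\noindent\emph{Step 1: dials.} For each $i\in\{1,\dots,k\}$ we build one copy of the following complex, called the $i$-th \emph{dial}. We omit $i$ from the notation when possible.

For $r\in\Z/N$ and each small cell $\sigma$ of $\R/\Z$, take a point $p_r^\sigma$. For each edge $e$ and each sign, take a $2N$-gon $P^{e,\pm}$ with initial corners $p^e_r$ and terminal corners $p^{e^\pm}_r$. Its $\alpha$-sides join $p_r^e$ to $p_r^{e^\pm}$, and its $\beta$-sides join $p_r^{e^\pm}$ to $p_{r-1}^e$. Each point is a corner of two polygons, with the same type in both. Glue the polygons at these points so that they occupy opposite quadrants. The sides then form closed curves $\alpha_r,\beta_r$, with
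\[
p_r^w\in\alpha_r\cap\beta_r\ \text{ for a vertex $w$},\qquad p_r^e\in\alpha_r\cap\beta_{r+1}\ \text{ for an edge $e$}.
\]
The boundary of the chain
\begin{equation}\label{eq: periodic}
\Pi_i=\sum_e(P^{e,+}-P^{e,-})
\end{equation}
is the sum of all curves of the dial, each with coefficient $\pm1$. We write $\lambda_i$ for the curve $\beta_0$ of the $i$-th dial.

\smallskip\noindent\emph{Step 2: gates.} Let $a$ be a gate. Work in dial $i(a)$, with $e=e(a)$ and $r=r(a)$, and put
\[
p_a=p^e_r,\qquad p_a^-=p^{e^-}_{r+1},\qquad p_a^+=p_r^{e^+}.
\]
In $P^{e,-}$, draw a new arc $\beta_a$ parallel to the side from $p_a$ to $p_a^-$. In $P^{e,+}$, draw a new arc $\alpha_a$ parallel to the side from $p_a$ to $p_a^+$. These arcs cut off thin rectangles $S_a^-$ and $S_a^+$. Call the two new corners of $S_a^\pm$ by the names $q_a^\pm$ and $s_a^\pm$, where $q_a^\pm$ is next to $p_a$. Different gates give disjoint rectangles, and none of them meets $\lambda_i$.

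The short segments $[p_a,q_a^-]\subset\alpha_r$ and $[p_a,q_a^+]\subset\beta_{r+1}$ border one of the two empty quadrants at $p_a$. For each $v$, take a polygon $Q_v$ with $4|G_v|$ corners, in the cyclic order
\[
\dots,\ q_a^-,\ p_a,\ q_a^+,\ o_a,\ q_{a'}^-,\ \dots,
\]
where $a'$ is the successor of $a$ in $G_v$ and $o_a$ is a new point. The corners $p_a,o_a$ are terminal. Glue $Q_v$ into this empty quadrant, along the two short segments, for every $a\in G_v$. Its side $[q_a^+,o_a]$ extends $\alpha_a$, and its side $[o_a,q_{a'}^-]$ extends $\beta_{a'}$. Thus
\begin{equation}\label{eq: corners}
\delta S_a^\pm=p_a^\pm+q_a^\pm-p_a-s_a^\pm,\qquad
\delta Q_v=\sum_{a\in G_v}(p_a+o_a-q_a^+-q_a^-).
\end{equation}

The types of the corners are compatible at every point, so the complex thickens to an oriented surface with boundary. Extend the arcs $\alpha_a,\beta_a$ through the collar to the boundary, and close up each of them through its own orientable band.

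\smallskip\noindent\emph{Step 3: twisting.} Choose oriented coordinates $(\R/\Z)\times[-1,1]$ on a thin neighborhood of $\lambda_i$. We arrange that the $\alpha$-curves cross it in vertical segments, one over the midpoint of each small cell. These segments divide the annulus into six \emph{columns}. The polygon $P^{e,+}$ enters the column between $e$ and $e^+$ from below, and $P^{e,-}$ enters the column between $e^-$ and $e$ from above. The opposite side of each column lies in the collar.

In particular, the points $(-1/12,1)$ and $(1/12,-1)$ lie in the collar. Join them by an arc that runs over a new band and misses all the curves. For $n\in\Z$, let $\gamma_{i,n}$ be the union of this arc with the image of the straight segment
\[
\text{from }(-1/12,\,1)\text{ to }(n+1/12,\,-1)\text{ in }\R\times[-1,1].
\]
The intersection points of $\gamma_{i,n}$ with the $\alpha$-curves correspond exactly to the small cells in $J_n$. Put $\gamma_{i,\infty}=\lambda_i$.

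Finally, add bands to make the surface connected, and call it $\Sigma$. Let $\cH_\bn$ be the diagram in which each $\lambda_i$ is replaced by $\gamma_{i,n_i}$, and let $M_\bn$ be its sutured manifold.

The diagram has equally many curves of the two kinds. Each of $\alpha_a$, $\beta_a$, and $\gamma_{i,n}$ for finite $n$ runs once over a band that no other curve meets. The $\alpha$-curves of the dials are linearly independent in $H_1(\Sigma)$, because each polygon is joined to the collar across a $\beta$-side. The same holds with $\alpha$ and $\beta$ exchanged. Hence $\cH_\bn$ is balanced.

\subsection{Generators}

We first suppose that $\bn\in\Z^k$. For a small cell $\sigma\subset J_{n_i}$, let $\bp_i^\sigma$ be the sum of the point of $\gamma_{i,n_i}$ corresponding to $\sigma$ and the points $p_r^{\sigma}$ of the $i$-th dial that do not lie on $\lambda_i$. If an edge $e\subset\R$ and its endpoint $e^\pm$ both lie in $J_{n_i}$, we now write $P_i^{e,\pm}$ for the corresponding polygon, with its side on $\lambda_i$ moved to the strand of $\gamma_{i,n_i}$ between $e$ and $e^\pm$. It is embedded, and
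\[
\delta P_i^{e,\pm}=\bp_i^{e^\pm}-\bp_i^e.
\]

The polygons $P_i^{e,\pm}$, $S_a^\pm$, and $Q_v$ form a basis for the group of domains. Indeed, a column crossed by $j$ full strands gives $j$ nested polygons. After removing the rectangles $S_a^\pm$, these are unions of $j$ regions, and the rest of the column is joined to $\partial\Sigma$. The two ends of the spiral lie in these remaining parts.

For a small cell $\sigma=\prod_i\sigma_i\subset J_\bn$, let $I(\sigma)$ be the set of $v$ such that the image of $\sigma$ lies in $X_v$.

\begin{lemma}\label{lem: generators}
The generators $\sum_i\bp_i^{\sigma_i}+\sum_ao_a$ lie in a single spin$^c$ structure $\fs_\bn$. The generators in $\fs_\bn$ are in bijection with the pairs $(\sigma,I)$, where $\sigma\subset J_\bn$ is a small cell and $I\subset I(\sigma)$.
\end{lemma}

\begin{proof}
The polygons $P_i^{e,\pm}$ connect the displayed generators. Let $\bx_0$ be one of them, and suppose that $\by=\bx_0+\delta\cD$ is a generator. Write
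\[
\cD=\cD_P-\sum_v\epsilon_vQ_v-\sum_{a,\pm}t_a^\pm S_a^\pm,
\]
where $\cD_P$ is a combination of the $P_i^{e,\pm}$. The part of $\bx_0+\delta\cD_P$ in the $i$-th dial is an integer combination of the $\bp_i^\sigma$. Its coefficients can be read off on $\gamma_{i,n_i}$, which the chains \eqref{eq: corners} do not meet. Since $\by$ has exactly one point on that curve, this part equals $\bp_i^{\sigma_i}$ for a single cell $\sigma_i$.

Let $a\in G_v$, $i=i(a)$, and $e=e(a)$. By \eqref{eq: corners}, the coefficients of $\by$ at the points of this gate are
\[
\begin{array}{c|c|c|c|c}
o_a&s_a^\pm&q_a^\pm&p_a^\pm&p_a\\ \hline
1-\epsilon_v&t_a^\pm&\epsilon_v-t_a^\pm&[\sigma_i=e^\pm]-t_a^\pm&[\sigma_i=e]-\epsilon_v+t_a^++t_a^-
\end{array}
\]
Here a bracket is $1$ if the equality holds in $\R/\Z$, and $0$ otherwise. All these numbers are nonnegative. The first three columns give $0\le t_a^\pm\le\epsilon_v\le1$. If $\epsilon_v=1$, then the last two force $\sigma_i\in\{e^-,e,e^+\}$ and $t_a^\pm=[\sigma_i=e^\pm]$. This holds for all $a\in G_v$, so $v\in I(\sigma)$. Thus $\by$ is determined by $\sigma$ and by the subset $I=\{v:\epsilon_v=1\}$ of $I(\sigma)$.

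Conversely, any such pair defines a $0$-chain with nonnegative coefficients whose total coefficient on every curve is one. This is a generator, from which $\sigma$ and $I$ can be read off.
\end{proof}

We write $\bx(\sigma,I)$ for this generator. The proof also shows that $\delta\cD=0$ implies $\cD=0$. Hence $H_2(M_\bn)=0$ and the diagram is admissible.

If some $n_i=\infty$, then the same proof applies with $\sigma_i\subset\R/\Z$. The periodic domains are freely generated by the corresponding $\Pi_i$. Every nonzero one has coefficients of both signs, so the diagram is again admissible. Passing to fully twisted coefficients amounts to lifting $\sigma_i$ to $\R$. Thus, in every case, the elements $\bx(\sigma,I)$ with $\sigma\subset J_\bn$ form a $\Z$-basis of the fully twisted complex.

\subsection{The differential}

\begin{lemma}\label{lem: differential}
We have
\[
\partial\bx(\sigma,I)=\sum_{\sigma'}\pm\bx(\sigma',I)+\sum_{v\in I}\pm\bx(\sigma,I\setminus\{v\}),
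\]
where $\sigma'$ runs over the codimension one faces of $\sigma$ that lie in $J_\bn$.
\end{lemma}

\begin{proof}
The domain from $\bx(\sigma,I)$ to $\bx(\sigma,I\setminus\{v\})$ is $Q_v+\sum_{a\in G_v,\pm}t_a^\pm S_a^\pm$, with $t_a^\pm$ as above. At each gate at most one rectangle is added, along a full side of $Q_v$. If $\sigma'$ is obtained by replacing an edge $\sigma_i=e$ by $e^\pm$, then the domain from $\bx(\sigma,I)$ to $\bx(\sigma',I)$ is $P_i^{e,\pm}$ with the rectangles $S_a^\pm$ removed, for all $a\in\bigcup_{v\in I}G_v$ with $i(a)=i$. Both kinds of domain are embedded polygons with convex corners, and there are no intersection points in their interiors. By (P), they give the stated terms.

Now let $\cD$ be any domain from $\bx(\sigma,I)$ to $\bx(\sigma',I')$ with nonnegative multiplicities. The multiplicities in the regions $Q_v$ show that $I'\subset I$. In the $i$-th dial, the coefficients of the $P_i^{e,\pm}$ record the monotone path from $\sigma_i$ to $\sigma_i'$. A path to the right uses the polygons $P_i^{e,+}$ with coefficient $+1$ and the polygons $P_i^{e,-}$ with coefficient $-1$. For a path to the left, the signs are reversed. Nested polygons therefore occur with the same sign and cannot cancel. Looking at multiplicities away from the annulus and the thin rectangles, we see that no coefficient $-1$ occurs. The signs alternate along the path, so either $\sigma_i'=\sigma_i$, or $\sigma_i$ is an edge with endpoint $\sigma_i'$.

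Hence $\sigma'$ is a face of $\sigma$, and $\cD$ is a composition of $|I|-|I'|+\dim\sigma-\dim\sigma'$ of the polygons above. This number is its Maslov index. So there are no further nonnegative domains of index one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: cubical}]
The elements $\bx(\sigma,\emptyset)$ span a subcomplex that agrees with $C_*(J_\bn,\emptyset)$ up to the signs of its matrix entries. The graph of codimension one face relations is the $1$-skeleton of a product of subdivided intervals or lines. Both systems of signs anticommute on each square of this product, because $\partial^2=0$. Their ratio is thus a cocycle on a contractible complex, and we can make them equal by changing the signs of the generators.

This change is unique up to an overall sign. If some $n_i=\infty$, it therefore commutes with translations up to a homomorphism $H_2(M_\bn)\to\{\pm1\}$. We remove that homomorphism by changing the orientation system \cite[\S3.6]{OS04}.

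The elements $\bx(\sigma,I)$ with $\sigma\subset\widetilde X$ span another subcomplex. Filter it by $\dim\sigma$. By Lemma \ref{lem: differential}, the graded piece for $\sigma$ is a cube of dimension $|I(\sigma)|\ge1$ with all edge maps $\pm1$, which is acyclic. The quotient by this subcomplex is $C_*(J_\bn,X)$. All the complexes are bounded and free, so the quotient map is a homotopy equivalence.
\end{proof}

\section{Twist families in the three-sphere}\label{sec: twist}

In this section, we keep $X$ fixed, take $\bn\in\Z^k$, and prove the following.

\begin{proposition}\label{prop: twist}
There exist an integer $g$, a twist family of knots $K_\bn$, a twist family of two-component links $L_\bn$, and Alexander bigradings $h_\bn$, such that
\[
SFH(M_\bn)\cong\HFK(K_\bn,g)\quad\text{and}\quad SFH(M_\bn,\fs_\bn)\cong\HFL(L_\bn,h_\bn).
\]
Moreover, $\HFK(K_\bn,g)$ is a direct summand of the abelian group $HF^+(S^3_1(K_\bn))$.
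\end{proposition}

\subsection{The embedding}

Write $M=M_{\mathbf 0}$. It is built from $\Sigma\times[0,1]$ by attaching $2$-handles along the $\alpha$-curves at level $0$ and along the $\beta$-curves at level $1$. Put $c_i=\lambda_i\times\{1/2\}$, framed by $\Sigma$. The curve $\gamma_{i,n}$ is obtained from $\gamma_{i,0}$ by $n$ left-handed Dehn twists along $\lambda_i$, and $\lambda_i$ misses the other $\beta$-curves. Hence $M_\bn$ is obtained from $M$ by $(-1/n_i)$-surgery on the $c_i$.

\begin{lemma}\label{lem: embedding}
The circles $c_i$ bound disjoint oriented surfaces in $M$. There is an orientation-preserving embedding $M\subset S^3$ under which they form a $0$-framed unlink.
\end{lemma}

\begin{proof}
The $2$-handles along $\alpha_a$, $\beta_a$, and $\gamma_{i,0}$ cancel the $1$-handles given by their bands. Let $\Sigma_i$ be the thickening of the $i$-th dial alone. Let $N_i$ be the union of $\Sigma_i\times[0,1]$ with the $2$-handles along all curves of this dial except $\lambda_i$. After the cancellation, $M$ is obtained from $\bigsqcup_iN_i$ by attaching $0$- and $1$-handles, which come from the $Q_v$ and the remaining bands.

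Consider the polygons of the dial at level $1/2$, together with a disk below for each $\alpha_r$ and a disk above for each $\beta_r$. Near a corner $p_r^\sigma$, the two quadrants and the two half-disks are arranged in a cycle. So their union is a closed connected surface, and it is orientable by \eqref{eq: periodic}. Omitting the disk for $\lambda_i$ leaves a surface $F_i\subset N_i$ with boundary $c_i$, and $N_i$ is a regular neighborhood of $F_i$. The upward push-off of $c_i$ misses $F_i$, so $F_i$ induces the given framing.

Embed the $N_i$ in disjoint balls of $S^3$, each as a neighborhood of a Seifert surface of the unknot with the same genus as $F_i$. The complement is connected, so the embedding extends over the $0$- and $1$-handles.
\end{proof}

By Lemma \ref{lem: embedding}, the surgeries do not change the first homology of any submanifold of $S^3$ that contains $M$. In particular, all the groups $H_1(M_\bn)$ are identified with one free abelian group $H$. It is the quotient of $H_1(\Sigma)$ by the curves of $\cH_{\mathbf 0}$ and the $\lambda_i$.

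\begin{lemma}\label{lem: finite}
There is a finite set $\Delta\subset H$, independent of $\bn$, such that $SFH(M_\bn,\fs)=0$ unless $\fs-\fs_\bn\in\Delta$.
\end{lemma}

\begin{proof}
The difference of the spin$^c$ structures of two generators is represented by a cycle of arcs that join them along the $\alpha$- and $\beta$-curves. On $\gamma_{i,n_i}$, choose the arc inside the annulus. Projecting each annulus onto $\lambda_i$ gives a homologous cycle that joins two generators of $\cH_{(\infty,\dots,\infty)}$. Its class in $H$ depends only on these two generators, and there are finitely many of them.
\end{proof}

\subsection{Seifert surfaces}

We say that a sutured manifold is a \emph{product extension} of $M$ if it is obtained by attaching product $0$- and $1$-handles. In a Heegaard diagram, this adds disks and bands along the boundary. It changes neither the Floer complex nor its spin$^c$ decomposition, and it is injective on $H_1$. For a Seifert surface $F$, let $S^3(F)$ be the complementary sutured manifold.

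\begin{lemma}\label{lem: Seifert}
There are connected Seifert surfaces $F$ and $F'$ in $S^3\setminus M$ with the following properties.
\begin{enumerate}
\item Both $S^3(F)$ and $S^3(F')$ are product extensions of $M$.
\item $K=\partial F$ is a knot, and $F$ has genus $g\ge2$.
\item $L=\partial F'$ has two components, and no nonzero element of $\Delta$ lies in the kernel of $H\to H_1(S^3\setminus L)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The closure $W$ of $S^3\setminus M$ is a connected balanced sutured manifold. It carries a possibly overtwisted contact structure with convex boundary divided by the sutures \cite{Eli}. By Honda--Kazez--Mati\'c \cite[Theorem 1.1]{HKM}, there is a graph in $W$ with endpoints on the sutures, such that both its neighborhood and the complement of its neighborhood are product disk decomposable. The neighborhood meets $\partial W$ in disks, each of which meets the sutures in one arc. Hence the complement has the form $F\times[0,1]$, and the union of $M$ with the neighborhood is a product extension of $M$.

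Plumbing a Hopf band onto $F$ inside $F\times[0,1]$ adds a product $1$-handle to $S^3(F)$. After several plumbings, (2) holds.

Choose a primitive class $\varphi\in H^1(S^3(F))$ that is nonzero on each of the finitely many nonzero elements of $\Delta$. By Alexander duality, $\varphi$ is the linking number with a primitive class of $H_1(F)$. Represent that class by a simple closed curve. Isotope the curve to the union of a properly embedded arc and a short arc in $\partial F$, and plumb a Hopf band along the first arc. Call the result $F'$. It has two boundary components. One of them consists of the short arc and one edge of the new band, so it is homotopic to the chosen curve in $F\times[0,1]$. The linking number with this component is $\pm\varphi$ on $H$, which proves (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: twist}]
The $c_i$ are disjoint from $F'$ and $F$ and are null-homologous in $M$, so they define twist families $K_\bn$ and $L_\bn$. The surfaces become Seifert surfaces $F_\bn$ and $F'_\bn$, whose complements are product extensions of $M_\bn$. By Juh\'asz \cite[Theorem 1.5]{Juh08},
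\[
\HFK(K_\bn,g)\cong SFH(S^3(F_\bn))\cong SFH(M_\bn).
\]

The group $\HFL(L_\bn)$ is the sutured Floer homology of the link exterior with two meridional sutures on each torus, and its spin$^c$ structures are the Alexander bigradings \cite[Proposition 9.2]{Juh06}. Decomposing along $F_\bn'$ gives $S^3(F_\bn')$. By \cite[Theorem 1.3]{Juh08} and \cite[Proposition 5.4]{Juh10}, there is a map $f$ on spin$^c$ structures, affine over $H_1(S^3(F'_\bn))\to H_1(S^3\setminus L_\bn)$, such that
\[
\HFL(L_\bn,h)\cong\bigoplus_{f(\fs)=h}SFH(S^3(F_\bn'),\fs)
\]
for every $h$ in its image. Put $h_\bn=f(\fs_\bn)$. By Lemmas \ref{lem: finite} and \ref{lem: Seifert}, only $\fs_\bn$ can contribute to this sum. By Theorem \ref{thm: cubical}, the answer does not depend on the orientation system.

For the last statement, we use the mapping cone formula \cite{OS08}. Since $K_\bn$ has genus at most $g$, it identifies $HF^+(S^3_1(K_\bn))$ with the kernel of a surjection
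\[
\bigoplus_{|s|\le g-1}H(A_s^+)\longrightarrow\bigoplus_{s=2-g}^{g-1}HF^+(S^3).
\]
On $H(A^+_{g-1})$, this map is the surjection $v_*$ onto one copy of $HF^+(S^3)$. The kernel of the chain map $v$ is $CFK^\infty\{i<0,\ j\ge g-1\}$, whose homology is $\HFK(K_\bn,g)$. Thus $\ker v_*\cong\HFK(K_\bn,g)$. Since $HF^+(S^3)$ is free abelian, $\ker v_*$ is a direct summand of the source, and hence of the kernel.
\end{proof}

\section{Cubical complexes from sheaves}\label{sec: sheaves}

In this section, we construct the subcomplexes $X$ to which we apply Theorem \ref{thm: cubical}. No Floer theory is involved.

\subsection{Periodic diagrams}

A \emph{large cell} is an open cell of the cubical structure on $\R^k$ with vertex set $\Z^k$.

\begin{definition}
A \emph{periodic diagram} is a pointed simplicial complex $Z$ with an action of $\Z^k$, together with a finite pointed subcomplex $Z_\sigma$ for each large cell $\sigma$. We require that $Z_{\sigma+g}=gZ_\sigma$, and that $Z_\sigma\subset Z_{\sigma'}$ when $\sigma'$ is a face of $\sigma$. Its total space is
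\[
E=\bigcup_\sigma\bar\sigma\times Z_\sigma\subset\R^k\times Z.
\]
Let $\Tot_\bn Z$ be the pointed space obtained from the part of $E$ over $\bar J_\bn$ by collapsing $\bar J_\bn\times\{*\}$ together with the part over $\bar J_\bn\setminus J_\bn$.
\end{definition}

\begin{proposition}\label{prop: model}
For every periodic diagram $Z$, there are $m\geq 0$ and a subcomplex $X\subset\R^{k+m}/\Z^{k+m}$ such that, for all $\bn\in(\Z\cup\{\infty\})^k$, the complex $C_*(J_{(\bn,1,\dots,1)},X)$ is quasi-isomorphic to $\widetilde C_{*-1}(\Tot_\bn Z)$. The quasi-isomorphism respects the translations in the directions with $n_i=\infty$.
\end{proposition}

\begin{proof}
For a small cell $\sigma\subset\R^k$, let $Z_\sigma$ denote the complex of the large cell containing it. Let $W_\sigma$ be the set of pairs $(\tau,z)$, where $\tau$ is a top-dimensional small cell having $\sigma$ as a face and $z$ is a vertex of $Z_\sigma$. Let $K_\sigma$ be the simplicial complex on $W_\sigma$ whose simplices are the sets with second coordinates spanning a simplex of $Z_\sigma$. The projection $K_\sigma\to Z_\sigma$ is a homotopy equivalence, because the preimage of each closed simplex is a simplex. These projections commute with translations and with the inclusions for faces.

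Let $W$ be the set of $\Z^k$-orbits in $\bigcup_\sigma W_\sigma$. It is finite, and we put $m=|W|$. Distinct integer translates of a closed small cube are disjoint, so each $W_\sigma$ injects into $W$. Thus $K_\sigma$ becomes a subcomplex of the simplex on $W$, which depends only on the image of $\sigma$ in $\R^k/\Z^k$. Radial projection identifies it with the cubical complex
\[
|K_\sigma|=\{t\in[0,1]^W:\ \max_wt_w=1,\ \{w:t_w\ne0\}\in K_\sigma\}.
\]
Identify $[0,1]^W$ with the small cube $[1/3,2/3]^m$. Put $E'=\bigcup_\sigma\bar\sigma\times|K_\sigma|\subset\R^k\times J_1^m$, and let $X$ be the image of $E'$ in the torus. Then $E'=\widetilde X\cap(\R^k\times J_1^m)$.

For a space $Y$ over $\R^k$, write $C(Y)$ for the chains of its part over $\bar J_\bn$, relative to its part over $\bar J_\bn\setminus J_\bn$. The equivariant map $E'\to E$ is a homotopy equivalence on the fiber over each cell, so $C(E')\to C(E)$ is a quasi-isomorphism. Therefore
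\[
C_*(J_{(\bn,1,\dots,1)},X)\simeq\Cone\big(C(E')\to C(\R^k\times J_1^m)\big)\simeq\Cone\big(C(E)\to C(\R^k)\big).
\]
The basepoint gives a section of $E\to\R^k$, so the last cone is quasi-isomorphic to $\widetilde C_{*-1}(\Tot_\bn Z)$.
\end{proof}

We build periodic diagrams by the following operation. Let $B$ be a closed box with corners in $\Z^k$, and let $S^{j-1}\to\bigcap_{\sigma\subset B}Z_\sigma$ be a map. Attach a $j$-cell along each translate of this map, and add the $g$-th cell to $Z_\sigma$ exactly when $\sigma\subset B+g$. We call this \emph{attaching a cell over $B$}. We keep $Z$ simplicial by using a simplicial approximation and the simplicial mapping cone, which does not affect the homotopy type of the diagram.

\subsection{Intervals and line bundles}

Let $x_i,y_i$ be homogeneous coordinates on the $i$-th factor of $\bP$. Let $\cE$ be a bounded complex whose terms are finite sums of line bundles $\cO(\bd)$ with all $d_i\ge0$. For a large cell $\sigma$, let $\be_\sigma\in\{0,1\}^k$ record which factors are edges, and put
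\[
A_\sigma=\Gamma(\bP,\cE(-\be_\sigma)).
\]
When the $i$-th factor of $\sigma$ is replaced by its right or left endpoint, map $A_\sigma\to A_{\sigma'}$ by multiplication by $x_i$ or $y_i$, respectively. Let $\Tot_\bn A$ be the total complex $\bigoplus_{\sigma\subset J_\bn}A_\sigma[\dim\sigma]$, with the cellular signs.

\begin{lemma}\label{lem: intervals}
For $\bn\in\Z^k$, the homology of $\Tot_\bn A$ is $\bH^*(\bP,\cE(\bn))$, up to regrading.
\end{lemma}

\begin{proof}
On $\bP^1$, consider the two-term complex
\[
\cK_n:\ \bigoplus_{\text{edges in }J_n}\cO(-1)\longrightarrow\bigoplus_{\text{vertices in }J_n}\cO,
\]
whose matrix is bidiagonal with entries $x$ and $-y$. The ranks of the terms are $n$ and $n+1$ if $n\ge0$, and $|n|$ and $|n|-1$ if $n<0$. The matrix has maximal rank at every point, so the homology of $\cK_n$ is a single line bundle. Taking determinants shows that it is $\cO(n)$.

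By definition, $\Tot_\bn A$ is the complex of global sections of $\cE\otimes(\cK_{n_1}\boxtimes\dots\boxtimes\cK_{n_k})$. The terms are sums of line bundles with all degrees at least $-1$, and these have no higher cohomology.
\end{proof}

\begin{proposition}\label{prop: two term}
Suppose that $\cE$ has two terms, $\phi:\bigoplus_j\cO(\bd_j')\to\bigoplus_i\cO(\bd_i)$. Then there is a periodic diagram $Z$ with $\widetilde H_*(\Tot_\bn Z)\cong\bH^*(\bP,\cE(\bn))$ for all $\bn\in\Z^k$. For $\bn=(\infty,\dots,\infty)$, the complex $\widetilde C_*(\Tot_\bn Z)$ is quasi-isomorphic over $\Z[\Z^k]$ to the two-term complex obtained from $\phi$ by setting $x_i=u_i$ and $y_i=1$.
\end{proposition}

\begin{proof}
Assign to an inclusion of boxes $\prod[a_i',b_i']\subset\prod[a_i,b_i]$ the monomial $\prod x_i^{a_i'-a_i}y_i^{b_i-b_i'}$. This is multiplicative under composition. It identifies the translates of $[\mathbf 0,\bd]$ that contain $[\mathbf 0,\bd']$ with the monomial basis of $\operatorname{Hom}(\cO(\bd'),\cO(\bd))$.

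Starting from a point, attach a $2$-cell over each box $[\mathbf 0,\bd_i]$. The intersection of the $Z_\sigma$ over $[\mathbf 0,\bd_j']$ is then a wedge of $2$-spheres with $\pi_2=\bigoplus_i\operatorname{Hom}(\cO(\bd_j'),\cO(\bd_i))$. Attach a $3$-cell over this box along the $j$-th column of $\phi$. The reduced cellular chain complexes of the $Z_\sigma$ now form the diagram $A$. So the first claim follows from Lemma \ref{lem: intervals}.

For the second claim, the projection $\Tot_{(\infty,\dots,\infty)}Z\to Z$ is an equivariant homology equivalence, because each cell of $Z$ appears over a contractible box. The reduced cellular complex of $Z$ is the stated one, where $u_i$ is the translation by $-1$ in the $i$-th direction.
\end{proof}

\subsection{General complexes}

For a longer complex, the columns of the differential need not be represented by spheres. This is the source of the groups $T_\bn$.

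\begin{proposition}\label{prop: general}
For any $\cE$ as above, there are a periodic diagram $Z$ and a positive integer $D$ such that, for all $\bn\in\Z^k$,
\[
\widetilde H_*(\Tot_\bn Z)\cong\bH^*(\bP,\cE(\bn))\oplus T_\bn,\qquad D\cdot T_\bn=0.
\]
\end{proposition}

\begin{proof}
Grade $\cE$ homologically and shift it into degrees $[b,b+\ell]$. Put $t=b+\ell+k+1$, and choose $b$ so large that $t+2^k\le2b-2$. Let $\Omega_\sigma$ be the topological abelian group associated to $A_\sigma$ by the Dold--Kan correspondence, so that $\pi_j\Omega_\sigma=H_j(A_\sigma)$. We construct $Z$, together with maps $Z_\sigma\to\Omega_\sigma$ that commute with translations and face maps, such that:
\begin{enumerate}
\item apart from the basepoint, the cells of $Z$ have dimensions in $[b,t+2^k]$;
\item $\pi_jZ_\sigma\to\pi_j\Omega_\sigma$ is an isomorphism for $j<t$;
\item $H_j(Z_\sigma;\Q)=0$ for $j\ge t$.
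\end{enumerate}

Start from a point, and treat the $2^k$ orbits of large cells in order of decreasing dimension. Attaching a cell over $\bar\sigma$ adds exactly one cell to $Z_\sigma$. Apart from the translates of $\sigma$, it affects only cells of lower dimension. An extension of $Z_\sigma\to\Omega_\sigma$ over the new cell determines compatible extensions for all translates and faces. So it suffices to treat a single map $Z_\sigma\to\Omega_\sigma$.

The homotopy groups involved are finitely generated, so finitely many cells of dimensions in $[b,t]$ achieve (2). The space $Z_\sigma$ is $(b-1)$-connected and has dimension at most $2b-2$. By the rational Hurewicz theorem, its rational homology in degrees $j\ge t$ has a basis represented by spheres. Attach cells along these spheres. The map extends because $\pi_j\Omega_\sigma=0$ for $j\ge t$, and now (2) and (3) both hold. Each orbit raises the dimension beyond $t$ by at most one, which gives (1).

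Let $HA_\sigma$ be the Eilenberg--Mac Lane spectrum of $A_\sigma$. By adjunction and the $H\Z$-module structure, we obtain maps of diagrams of spectra
\[
\Sigma^\infty Z_\sigma\longrightarrow H\Z\wedge Z_\sigma\longrightarrow HA_\sigma.
\]
The construction $\Tot_\bn$ is the cofiber of the map between the homotopy colimits over the cells of $\bar J_\bn\setminus J_\bn$ and of $\bar J_\bn$. So it applies to these diagrams, and it gives
\begin{equation}\label{eq: Hurewicz}
\pi_j^s(\Tot_\bn Z)\longrightarrow\widetilde H_j(\Tot_\bn Z)\xrightarrow{\ \rho\ }H_j(\Tot_\bn A).
\end{equation}
By (2) and the Freudenthal theorem, each map $\Sigma^\infty Z_\sigma\to HA_\sigma$ is $t$-connected. Hence the composition \eqref{eq: Hurewicz} is an isomorphism for $j<t$. Its target vanishes for $j\ge t$, so $\rho$ is a split surjection in every degree.

By (2) and (3), each map $H\Z\wedge Z_\sigma\to HA_\sigma$ is a rational equivalence. There are finitely many orbits, so one integer $D_0$ annihilates the homotopy groups of all the cofibers. Filtering by $\dim\sigma$, we see that $D=D_0^{k+1}$ annihilates the homotopy groups of the cofiber after applying $\Tot_\bn$. These groups surject onto $T_\bn=\ker\rho$. Lemma \ref{lem: intervals} finishes the proof.
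\end{proof}

\section{Realization theorems and applications}\label{sec: proofs}

In this section, we prove the results stated in the introduction.

\subsection{Realization theorems}

\begin{proof}[Proof of Theorem \ref{thm: sheaf}]
The multigraded ring $\Z[x_1,y_1,\dots,x_k,y_k]$ has finite global dimension, and its finitely generated graded projective modules are free. Hence $\cF$ is quasi-isomorphic to a bounded complex of sums of line bundles. Translating the index of a twist family gives another twist family. So we may tensor by a fixed line bundle and assume that all degrees are nonnegative.

Take $Z$ from Proposition \ref{prop: general}, or from Proposition \ref{prop: two term} if there are two terms. Take $X$ from Proposition \ref{prop: model}. By Theorem \ref{thm: cubical},
\[
SFH\big(M_{(\bn,1,\dots,1)},\fs_{(\bn,1,\dots,1)}\big)\cong\bH^*(\bP,\cF(\bn))\oplus T_\bn.
\]
Now apply Proposition \ref{prop: twist}, and perform the last $m$ twists once and for all. The isomorphism $HF^+\cong HM$ is the main theorem of \cite{KLT}.
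\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Write $\cL$ as a ratio of two very ample line bundles. This gives a closed embedding $\iota:V\to\bP^r\times\bP^r$ with $\cL=\iota^*\cO(1,-1)$. Let $\pi:(\bP^1)^r\to\bP^r$ be the multiplication of $r$ linear forms in two variables. It is finite and flat, and $\pi^*\cO(1)=\cO(1,\dots,1)$.

Put $\mathcal U=\cO(0,1,\dots,r-1)$. For $1\le j\le r$, one factor of $\mathcal U\otimes\pi^*\cO(-j)$ is $\cO(-1)$, so this bundle has no cohomology. Also $R\Gamma(\mathcal U)=\Z^{r!}$. Beilinson's resolution of the diagonal \cite{Bei} now gives $\pi_*\mathcal U\cong\cO^{\oplus r!}$. Let
\[
\cF=(\pi\times\pi)^*\iota_*\cG\otimes(\mathcal U\boxtimes\mathcal U).
\]
By the projection formula,
\[
H^*\big((\bP^1)^{2r},\cF(n,\dots,n,-n,\dots,-n)\big)\cong H^*(V,\cG\otimes\cL^n)^{\oplus(r!)^2}.
\]
The result follows from Theorem \ref{thm: sheaf}, with $d=(r!)^2$.
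\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: local}]
After multiplying by a unit, the entries of $\phi$ are polynomials. Homogenize them to obtain a map $\cO^a\to\cO(\bd)^b$. Apply Propositions \ref{prop: two term} and \ref{prop: model}, and then Theorem \ref{thm: cubical} with index $(\infty,\dots,\infty,1,\dots,1)$. Quasi-isomorphic bounded complexes of free $R$-modules are homotopy equivalent.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{cor: growth}]
Let $E$ be an elliptic curve over $\Q$. On $S=E\times E$, let $F_1,F_2,F_3$ be the fibers over the origin of the two projections and of the addition map. Then $F_i^2=0$, and $F_i\cdot F_j=1$ for $i\ne j$. Put
\[
V=\bP(\cO\oplus\cO(F_1))\times_S\bP(\cO\oplus\cO(F_2)),\qquad\cL=\cO(2,2)\otimes\cO(F_1+F_2-F_3).
\]
For $n\ge0$, pushing forward to $S$ gives
\[
H^*(V,\cL^n)=\bigoplus_{0\le i,j\le2n}H^*\big(S,\cO((n+i)F_1+(n+j)F_2-nF_3)\big).
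\]
By Riemann--Roch, the $(i,j)$ summand has Euler characteristic $ij-n^2$. When this is nonzero, the cohomology lies in one degree \cite[\S16]{Mum}. The remaining $O(n)$ summands each have dimension $O(n^2)$. Hence
\[
\dim H^*(V,\cL^n)=n^4\int_0^2\!\!\int_0^2|st-1|\,ds\,dt+O(n^3).
\]
The integral of $st-1$ over this square is zero. So the integral above is twice that of the positive part, namely
\[
2\int_{1/2}^2\Big(2s-2+\frac1{2s}\Big)ds=\frac32+2\log2.
\]
Extend $(V,\cL)$ over $\Z$ by taking the closure in $\bP^r\times\bP^r$, and apply Theorem \ref{thm: main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: elliptic}]
Let $V\subset\bP^2_\Z$ be the Weierstrass cubic, with zero section $O$. The section $P$ lies in the smooth locus, so $\cL=\cO(P-O)$ is a line bundle and $\cL^n\cong\cO(Q-O)$ for $Q=nP$. Consider
\[
0\to\cO(Q-O)\to\cO(Q)\to\cO(Q)|_O\to0.
\]
The cohomology of $\cO(Q)$ is a copy of $\Z$ in degree zero, generated by the canonical section. The restriction of this section to $O$ vanishes on the scheme $Q\cap O$. Since $x/y$ is a local parameter along $O$, this scheme is $\operatorname{Spec}\Z/B_n$. Thus $H^*(V,\cL^n)\cong\Z/B_n$ for $n\ge1$.

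A prime $p$ divides $B_n$ exactly when $nP$ reduces to $O$ modulo $p$. Both claims now follow from Theorem \ref{thm: main}, the second for all primes of good reduction that do not divide $D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: universal}]
Let $k=5$, let $\cF$ be the structure sheaf of the hypersurface defined by
\[
f=(x_1x_2x_3x_4-y_1y_2y_3y_4)^2,
\]
and take $\bn=(n,n,-n,-n,n)$ with $n\ge2$. The fifth factor contributes $\Z^{n+1}$. Thus $H^2(\cF(\bn))$ is the sum of $n+1$ copies of the cokernel of
\[
f:H^2(\cO(n-2,n-2,-n-2,-n-2))\longrightarrow H^2(\cO(n,n,-n,-n)).
\]
Index the monomial bases by the exponents $w\in\Z^4$ of $x_1,\dots,x_4$. The source has $w_1,w_2\in[0,n-2]$ and $w_3,w_4\in[-n-1,-1]$. The target has $w_1,w_2\in[0,n]$ and $w_3,w_4\in[-n+1,-1]$. The map is a direct sum over the lines parallel to $(1,1,1,1)$.

For $2\le j\le n$, consider the line $w(s)=(s,\,s+n-j,\,s-n,\,s-j)$. It meets the basis of the source for $0\le s\le j-2$, and that of the target for $1\le s\le j-1$. On this line the map is $[s]\mapsto[s]-2[s+1]+[s+2]$, with terms out of range omitted. This is the negative of the Cartan matrix of type $A_{j-1}$, whose cokernel is $\Z/j$. Now apply Theorem \ref{thm: sheaf}.
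\end{proof}

\section{Further directions}\label{sec: further}

In this section, we mention four questions that we have not settled.

First, we expect a converse to Theorem \ref{thm: sheaf}. In view of \cite{LP}, the Floer homology of an arbitrary twist family should be the cohomology of the twists of a complex of sheaves on a product of nodal cubics. Our examples would then be pushed forward from the normalization.

Second, the groups $T_\bn$ arise because our Floer complexes are chain complexes of spaces. We do not know whether Theorem \ref{thm: sheaf} holds with $T_\bn=0$ for every $\cF$.

Third, Theorem \ref{thm: local} is proved only in sutured Heegaard Floer theory. It would be natural to prove its analogue for closed manifolds with the monopole local systems of \cite{QY}.

Finally, our manifolds have large Floer homology outside the spin$^c$ structure that we compute. The method therefore does not decide whether an L-space over $\Q$ must be an L-space over $\Z$.

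\end{document}
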